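# Categorical enumerative invariants and large N duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the closed string field theory of a Calabi–Yau $A_\infty$-algebra is equivalent to the large $N$ limit of its open string field theory, and that the latter computes the categorical enumerative invariants in all genera. When Hochschild chains are replaced by cyclic words, all string vertices except two act by zero. What remains is a cubic Batalin–Vilkovisky complex. Periodic cyclic homology acts on it by an explicit sum over ribbon graphs whose weights are Pfaffians. For a smooth and proper algebra the homology of this complex is Givental's Fock module, and the class of the constant $1$ is the total descendent potential. The resulting formula for the invariants contains no string vertices.

**Contents.** 1. Introduction. 2. The cubic complex. 3. String vertices in cyclic variables. 4. Rooted graphs and Pfaffian weights. 5. Enumerative invariants from the cubic complex.

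## 1. Introduction

**1.1.** Costello [Cos2] attached invariants of all genera to a smooth and proper Calabi–Yau category with a splitting of its Hodge filtration. His construction rests on the string vertices of Sen–Zwiebach, an infinite system of chains on the moduli spaces of curves. Căldăraru, Costello and Tu [CCT] realized these chains by ribbon graphs. Căldăraru and Tu [CT] then obtained a Feynman sum for the resulting categorical enumerative invariants (CEI).

The string vertices remain the implicit ingredient of this sum. Each one is found by solving a linear system in a graph complex, once all the earlier ones are known. Only the first few have been written down.

**1.2.** A second route to the same invariants has long been expected. A Calabi–Yau algebra defines a gauge theory of Chern–Simons type, its open string field theory, for matrices of any size $N$. Large $N$ duality predicts that this gauge theory knows the closed string partition function. The prototype is Kontsevich's matrix model for the invariants of a point [Kon]. Barannikov [Bar2] proposed matrix integrals for general cyclic algebras. Costello–Li [CL] showed that on flat space the coupling to holomorphic Chern–Simons theory determines the quantization of BCOV theory. Ulmer [Ulm1] asks for a general mechanism producing large $N$ models that encode the invariants of a Calabi–Yau category.

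We give such a mechanism, and it removes the string vertices from the theory.

**1.3.** We need some notation. Let $A$ be a cyclic $A_\infty$-algebra of odd dimension, let $V=\Pi A$ be its parity shift, and let $\mathcal C$ be the space of non-empty cyclic words in $V$. The inverse $\sum e_a\otimes e^a$ of the pairing defines operators that split one word or join two:
$$\delta(w)=\sum (w_1e_a)(w_2e^a),\qquad \mu(w,w')=\sum (w\,e_a\,w'\,e^a).$$
The *cubic complex* of $A$ is
$$\mathcal N=(\operatorname{Sym}\mathcal C)[[\lambda]],\qquad D=b+\Delta+\lambda(\delta+\mu).$$
Here $b$ is the cyclic Hochschild differential, and $\Delta$ is $\mu$ followed by the potential of $A$. The dual of $\mathcal N$ is the Batalin–Vilkovisky (BV) complex of multi-trace functions of the gauge theory at large $N$, see (2.5).

On the closed string side, let $L$ be the Hochschild complex of $A$ and put $L_-=L[u^{-1}]$. The string vertices define a differential $D^{\mathcal V}$ on $\mathcal F=(\operatorname{Sym}L_-)[[\lambda]]$, with terms of every order in $\lambda$. It is the BV differential of the interacting closed string field theory, see (3.3). Let $\pi:\mathcal F\to\mathcal N$ be induced by the projection of $L_-$ onto $\mathcal C$.

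**1.4. Theorem A.** *For every choice of string vertices we have $\pi D^{\mathcal V}=D\pi$. The map $\pi$ is a quasi-isomorphism.*

**1.5.** The invariants cannot be read off from the complex alone. One also needs the action of the Weyl algebra of periodic cyclic homology. For $\gamma=\sum\gamma_mu^m\in L((u))$ define
$$J(\gamma)=\sum_{m\ge0}\ \sum_{\Gamma}\ \frac{m!}{(2m)!}\cdot\frac{\operatorname{Pf}(\omega_\Gamma)}{2^{e_2(\Gamma)}}\cdot\Gamma(\gamma_m)\ \in\ \operatorname{End}(\mathcal N). \tag{1}$$
The inner sum runs over rooted ribbon graphs with $2m$ edges, all of which border the root face. The number $e_2(\Gamma)$ counts the edges with both sides on that face, and $\omega_\Gamma$ is a rooted version of Kontsevich's two-form. The operator $\Gamma(\gamma_m)$ is the Feynman amplitude with $\gamma_m$ written along the root face. Definitions are in (4.1) and (4.2).

**1.6. Theorem B.** *The map $J:L((u))\to\operatorname{End}(\mathcal N)$ is a chain map. Up to homotopy, $\pi$ intertwines it with the action of $L((u))$ on $(\mathcal F,D^{\mathcal V})$. For cycles $\gamma,\gamma'$ the induced operators on $H(\mathcal N)$ satisfy*
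$$[J(\gamma),J(\gamma')]=\langle\gamma,\gamma'\rangle_{\rm res}.$$

**1.7. Theorem C.** *Assume that $A$ is smooth and has the Hodge–de Rham degeneration property. Let $s$ be a splitting of its Hodge filtration, and $HP_*(A)=H_+\oplus H_-$ the resulting polarization.*

1. *There is an isomorphism of Weyl modules $H(\mathcal N)\cong(\operatorname{Sym}H_-)[[\lambda]]$ which sends the class of $1$ to the total descendent potential $\mathcal D^{A,s}$.*
2. *There is a unique $\mathbb K[[\lambda]]$-linear functional $\mathbb E_s$ on $H(\mathcal N)$ with $\mathbb E_s(1)=1$ and $\mathbb E_s\circ J(y)=0$ for all $y\in H_-$. The CEI are its cumulants: for $x_1,\dots,x_n\in H_+$,*
$$\mathbb E_s\big(J(x_1)\cdots J(x_n)\,1\big)=\sum_{\{1,\dots,n\}=I_1\sqcup\dots\sqcup I_r}\pm\prod_{j=1}^r\ \sum_g\lambda^{2g-2+|I_j|}\,\langle x_{I_j}\rangle^{A,s}_g .$$
*The sum is over unordered partitions, with Koszul signs.*

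A closed formula for $\mathbb E_s$ is given in (5.3). Its only further input is a contraction of the cyclic complex of $A$ onto its homology.

**1.8. Remark.** Theorems A and B do not require smoothness. They also give a closed formula, in every genus, for the string vertices with one input and cyclic outputs (Corollary 4.8). For the three smallest graphs the weights in (1) are $\frac12$, $\frac14$ and $\frac1{24}$. These are the coefficients found recursively in [CCT].

**1.9.** Theorem A comes from a count of degrees. A string vertex has the degree of a fundamental chain. Once its framings are forgotten, this degree leaves room only for graphs with a single edge.

Theorem B is a localization argument. The circle rotates the root around its face with finite stabilizers, so the Tate complex of rooted graphs is acyclic. A universal action of $L((u))$ is therefore determined by its leading term. Stokes' theorem shows that (1) is such an action.

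**1.10. Earlier work.** The complex $\mathcal N$ is not new. Its operations appear in [Bar1, Ham, CFL], and their graph calculus and twisting in [MW, Mer]. Its relation to matrices is studied in [Bar2, GGHZ, Ulm1]. Ulmer [Ulm2] combines the dual complex with the closed string complex, as a step towards open-closed invariants. To our knowledge, none of these works recovers the closed invariants from it.

The two-form is due to Kontsevich [Kon]. Igusa [Igu] and Mondello [Mon] related its powers to Witten cycles. For a point, the theorem of Di Francesco–Itzykson–Zuber [DIZ] on polynomial averages in the Kontsevich model is a precursor of Theorem C, and Tu [Tu] computed the CEI. Recursions, as opposed to closed formulas, for string vertices are given in [ST] and, in the hyperbolic setting, in [FV].

**1.11. Standing assumptions.** The field $\mathbb K$ has characteristic zero. Everything is $\mathbb Z/2$-graded, and signs follow the Koszul rule. The algebra $A$ is finite dimensional and strictly unital, and its pairing is odd. This costs nothing for CEI. Every smooth and proper Calabi–Yau category has a unital cyclic model [AT], and even dimension reduces to odd dimension without changing the invariants [AT, Appendix B].

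In [CCT] a term of genus $g$ with $n$ inputs and outputs carries the factor $\hbar^g\lambda^{2g-2+n}$. The sums of this form make up a sub-DGLA and direct factor of each DGLA there. We work in it and set $\hbar=1$, since $g$ can be recovered from $n$ and the power of $\lambda$.

## 2. The cubic complex

In this section we describe the differential $D$ by graphs with one edge. We also fix a model of the Hochschild complex that maps to cyclic words.

**2.1. Cyclic algebras.** The inverse of the pairing is an odd symmetric tensor $C=\sum e_a\otimes e^a\in V\otimes V$. We regard $m_1$ as the differential of $V$. The other products are encoded by an even functional $S$ on $\mathcal C$, vanishing on words of length less than three:
$$m_n(v_1,\dots,v_n)=(-1)^{|v_1|+\dots+|v_n|}\sum S(v_1,\dots,v_n,e_a)\,e^a .$$
The functional $S$ vanishes on words of length at least four that contain the unit, and
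$$\sum S(v,1,e_a)\,e^a=v. \tag{2}$$

**2.2. Graphs and their values.** A *graph* is a ribbon graph with black and white vertices. Its half-edges are either paired into edges or unpaired, and the unpaired ones are called *hairs*. Hairs count towards valence.

A face is traced by turning around a vertex in its cyclic order, crossing to the other end whenever an edge is met. Thus each hair lies in one face, and the hairs of a face are cyclically ordered. An *orientation* is an ordering of the edges up to even permutations.

Suppose an oriented graph has $E$ edges and $\nu$ black vertices, and its hairs carry letters from $V$. Form the tensor $C^{\otimes E}\otimes(\text{letters})$ and permute its factors to obtain a cyclic word at each vertex. Apply $S$ to the black words, multiply the white words in $\operatorname{Sym}\mathcal C$, and multiply by $\lambda^{E-\nu}$. The result is the *value* of the graph. It changes sign with the orientation, because $C$ is odd.

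**2.3. The differential.** A type of connected graph with one edge defines an operator on $\mathcal N$. Remove one factor for each face, write these words along the faces in all possible ways, and multiply by the value. We obtain:

- $\lambda\delta$ from an edge with two white ends;
- $\lambda\mu$ from a loop at a white vertex;
- $b-m_1$ from an edge with one black and one white end;
- $\Delta$ from a loop at a black vertex.

An edge with two black ends gives a scalar. The $A_\infty$ relations say that
$$S(m_1w)+(S\otimes S)(\delta w)=0. \tag{3}$$

**2.4. Lemma.** *We have $D^2=0$.*

*Proof.* The operator $(\delta+\mu)^2$ is a sum over graphs with white vertices and two ordered edges. Each graph occurs with both orders, so the sum vanishes. Since $C$ is closed, $m_1+\lambda(\delta+\mu)$ has square zero. By (3), the algebra automorphism $w\mapsto w+\lambda^{-1}S(w)$ conjugates this operator into $D$. ∎

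**2.5. Large $N$.** This paragraph is not used in the proofs. A functional on $\mathcal N$ defines a multi-trace function $f$ on $V\otimes\mathfrak{gl}(N|N)$ for every $N$. The transpose of $\delta+\mu$ becomes the BV Laplacian $\Delta_{BV}$ of this space [Bar2, GGHZ]. The transpose of $D$ is therefore
$$f\mapsto e^{-S/\lambda}(m_1+\lambda\Delta_{BV})(e^{S/\lambda}f).$$
Thus cocycles on $\mathcal N$ are solutions of the quantum master equation of the gauge theory. In Theorem C a splitting singles out one of them, up to coboundaries.

**2.6. Hochschild chains.** Adjoin to $V$ an odd letter $\epsilon$, which acts as a new strict unit. Let $L$ be spanned by the words $v_0v_1\cdots v_n$ with $n\ge0$ and $\epsilon v_1\cdots v_n$ with $n\geq1$, where $v_i\in V$. It carries the Hochschild differential $b$ and the Connes operator
$$B(v_0\cdots v_n)=\sum_i\pm\,\epsilon\, v_i\cdots v_nv_0\cdots v_{i-1},\qquad B(\epsilon v_1\cdots v_n)=0 .$$
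Put $d=b+uB$, $L_+=uL[[u]]$ and $L_-=L((u))/L_+$. We write $\gamma=\gamma_++\gamma_-$ for the two parts of a Laurent series.

Let $\bar L$ be the shifted normalized Hochschild complex used in [CCT], and let $q:L\to\bar L$ send $\epsilon$ to $1$. Let $\pi:L_-\to\mathcal C$ send $v_0\cdots v_n$ to its cyclic word, and kill negative powers of $u$ and words containing $\epsilon$. Both maps are quasi-isomorphisms. For associative algebras see [Lod, Chapters 1 and 2]; the general case follows by filtering by word length.

**2.7. Universal identities.** Let $\mathcal T$ be the dg tensor category freely generated by an object $V$, an odd symplectic form on it, and cyclic functionals $S$ of each length at least three, with differential given by (3). Its morphisms have a basis of graphs with black vertices.

The objects $\mathcal N$ and $L$ make sense in a completion of $\mathcal T$, and we carry out the graph calculations of Sections 3 and 4 there. This allows us to compare coefficients of graphs. The resulting identities then specialize to every algebra $A$.

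## 3. String vertices in cyclic variables

We recall the combinatorial string vertices and let them act as differential operators. This defines the closed string complex together with an action of $L((u))$. We then prove Theorem A.

**3.1. Combinatorial string vertices.** A *black-and-white graph* of type $(g,k,l)$ is a connected graph of genus $g$ with $k\ge1$ faces and $l$ white vertices. Each face contains one hair called its *leg*. Black vertices have valence at least three. Each white vertex has a starting half-edge, which may be an extra hair carrying the unit. There are no other hairs. The degree is
$$\sum_{\text{black}}(\operatorname{val}-3)+\sum_{\text{white}}(\operatorname{val}-1).$$

These graphs form a dg PROP which acts on $\bar L$ [KS, Cos1, WW]. The first letter of each input word is put on a leg. The remaining letters are attached, in order and in all possible ways, at the corners of its face. One takes the value as in (2.2), without the factor of $\lambda$, and reads each white word from its starting half-edge. The proof of this theorem is an identity of graphs, so it applies in any dg tensor category. The circle with one leg on each side gives the Mukai pairing.

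We use the following results of [CCT].

- The string vertex $\widehat{\mathcal V}_{g,k,l}$ is a finite combination of graphs of type $(g,k,l)$, with powers of $u^{-1}$ at the inputs and outputs. Counting $u^{-1}$ in degree two, it has degree $6g-7+3k+2l$. A power $u^{-i}$ at an input extracts the coefficient of $u^{i+1}$.
- We have $\widehat{\mathcal V}_{0,1,2}=\frac12\mathsf T$, where $\mathsf T$ is a segment with two white ends and a leg in the middle.
- The image $\widehat\beta$ of the string vertices is a Maurer–Cartan element of the DGLA
$$\widehat{\mathfrak h}=\bigoplus_{k\ge1,\,l}\operatorname{Hom}\big(\operatorname{Sym}^k\Pi\bar L_+,\operatorname{Sym}^l\bar L_-\big)[[\lambda]].$$
Its differential is $d+\iota+\Delta$, where $\iota$ turns an output into an input. Its bracket sews any positive number of outputs to inputs through the map $\theta(y)=uBy_0$, where $y_0$ is the coefficient of $u^0$.

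**3.2. Lemma.** *With $\epsilon$ in place of the unit, the same formulas define an action of the PROP on $L$. This holds in $\mathcal T$, and for a unital algebra the map $q$ intertwines the two actions.*

*Proof.* Add to $V$ the letter $\epsilon$ and a dual letter $\epsilon^*$. Extend $S$ by the cubic terms that make $\epsilon$ a strict unit. This gives a unital cyclic algebra, so the PROP acts on its normalized complex. The only non-zero value of $S$ involving $\epsilon^*$ is $S(\epsilon,\epsilon,\epsilon^*)$. Call a vertex with these labels *special*.

Consider a non-zero term in which $\epsilon^*$ occurs, but not at a white vertex. Then there is a special vertex. Each of its two letters $\epsilon$ is either on a leg, or on an edge whose other end carries $\epsilon^*$ and is again special. They are not both on legs, since these legs would lie in the same face.

So we can follow such edges indefinitely. A special vertex can be entered in only one way, so every such path returns to its start. Hence the whole graph is a circle of special vertices with one leg each, and every input is the one-letter word $\epsilon$.

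In all other cases a non-zero term either has $\epsilon^*$ in an output or does not contain $\epsilon^*$. The tensors containing $\epsilon^*$ are therefore preserved, and the PROP acts on the quotient $\mathbb K\epsilon\oplus L$. This action preserves $L$ and is given by the stated formulas. Compatibility with $q$ is visible from them. ∎

From now on $\widehat\beta$ and $\widehat{\mathfrak h}$ are formed with $L$, unless we say otherwise.

**3.3. The closed string complex.** The residue pairing on $L_+\otimes L_-$ is the chain map
$$\langle xu^{j+1},yu^{-j}\rangle_{\rm res}=(-1)^j\langle x,y\rangle_{\rm Muk}.$$
The free theory is $\mathcal F$ with differential $d+\Delta$, where $\Delta$ contracts two factors using $\langle\theta y,y'\rangle_{\rm res}$. An element $\gamma\in L((u))$ acts on it by
$$J^0(\gamma)=\gamma_-+\partial_{\gamma_+},$$
where $\partial_x$ is the derivation $y\mapsto\langle x,y\rangle_{\rm res}$. The commutator $[J^0(\gamma),J^0(\gamma')]$ is the scalar $\langle\gamma,\gamma'\rangle_{\rm res}$.

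To deform the differential and the action together, we use the cone
$$U=L_-\oplus\Pi L((u)),\qquad d(\Pi\gamma)=\gamma_--\Pi d\gamma .$$
Setting $\theta(\Pi\gamma)=\gamma_+$ extends $\theta$ to an odd chain map $U\to L_+$. Extend $\Delta$ to $(\operatorname{Sym}U)[[\lambda]]$ by pairing $z\in U$ with $y\in L_-$ through $\langle\theta z,y\rangle_{\rm res}$. Two elements of $\Pi L((u))$ pair to zero. Then $(d+\Delta)^2$ is the operator that contracts two factors $\Pi\gamma$, $\Pi\gamma'$ to $\pm\langle\gamma,\gamma'\rangle_{\rm res}$.

For $\phi\in\widehat{\mathfrak h}$ with $k$ inputs, let $\phi^\flat$ be the following differential operator on $(\operatorname{Sym}U)[[\lambda]]$. It removes $k$ factors in all possible ways, applies $\phi\circ\theta^{\otimes k}$, and multiplies by the result.

**3.4. Lemma.** *For $\phi,\psi\in\widehat{\mathfrak h}$ we have*
$$[\phi^\flat,\psi^\flat]=\{\phi,\psi\}^\flat,\qquad [d+\Delta,\phi^\flat]=\big((d+\iota+\Delta)\phi\big)^\flat .$$
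*If $\beta\in\lambda\mathcal F$ is even and satisfies the quantum master equation, then*
$$e^{-\beta}(d+\Delta)e^{\beta}=d+\Delta+(\iota\beta)^\flat .$$

*Proof.* In $\phi^\flat\psi^\flat$, the terms where $\phi$ removes $r\ge1$ outputs of $\psi$ are the $r$-fold sewings that define the bracket. The terms with $r=0$ cancel in the commutator.

The commutator with $d$ gives $(d\phi)^\flat$, since $\theta$ is a chain map. In $[\Delta,\phi^\flat]$, the operator $\Delta$ either pairs two outputs of $\phi$, or pairs one output with an untouched factor $z$ through $\langle\theta z,-\rangle_{\rm res}$. These two kinds of terms are $(\Delta\phi)^\flat$ and $(\iota\phi)^\flat$.

The last formula is the same calculation with no inputs. Its term of order zero vanishes by the master equation. ∎

Put $\mathbb D=d+\Delta+\widehat\beta^{\,\flat}$. The lemma and the Maurer–Cartan equation give $\mathbb D^2=(d+\Delta)^2$. Define $D^{\mathcal V}$ as the restriction of $\mathbb D$ to $\mathcal F$, and define $J^{\mathcal V}$ by
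$$\mathbb D(\Pi\gamma\cdot f)=J^{\mathcal V}(\gamma)f-\Pi d\gamma\cdot f-(-1)^{|\gamma|}\,\Pi\gamma\cdot D^{\mathcal V}f,\qquad f\in\mathcal F .$$
Explicitly,
$$J^{\mathcal V}(\gamma)=\gamma_-+\partial_{\gamma_+}+\widehat\beta(\gamma_+,\theta-,\dots,\theta-). \tag{4}$$

Now apply $\mathbb D^2=(d+\Delta)^2$ to elements with zero, one and two factors from $\Pi L((u))$. We find, in turn, that:

- $D^{\mathcal V}$ is a differential;
- $J^{\mathcal V}:L((u))\to\operatorname{End}(\mathcal F,D^{\mathcal V})$ is a chain map;
- for cycles $\gamma,\gamma'$, the commutator $[J^{\mathcal V}(\gamma),J^{\mathcal V}(\gamma')]$ is homotopic to $\langle\gamma,\gamma'\rangle_{\rm res}$.

**3.5. Proof of Theorem A.** Consider a graph in $\widehat{\mathcal V}_{g,k,l}$ that contributes to $\pi\widehat\beta^{\,\flat}$ on $\mathcal F$. Each input has the form $uBy_0$, and each output is projected by $\pi$. So the graph carries no power of $u^{-1}$, and it has no unit hair at a white vertex. Every leg carries $\epsilon$, so it must sit at a trivalent black vertex.

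Let the graph have $E$ edges and $\nu$ black vertices. Euler's formula $\nu+l-E+k=2-2g$ shows that its degree is
$$2E+k-3\nu-l=6g-6+4k+2l-E .$$
This must equal $6g-7+3k+2l$, so $E=k+1$.

By (2), a trivalent vertex carrying $\epsilon$ can be erased, which joins its two edges into one. After erasing all $k$ legs we are left with a single edge. No black vertex remains, since it would have valence at least three. So the graph is an edge with two white ends, or a loop at a white vertex. Because $B$ sums over all rotations of a word, the corresponding operator is a multiple of $\delta$ or of $\mu$.

In the same way, erasing one leg of the Mukai graph leaves a loop at a black vertex. Hence
$$\pi D^{\mathcal V}=(b+c_0\Delta+c_1\lambda\delta+c_2\lambda\mu)\,\pi$$
for universal constants $c_i$, with $c_0=\pm1$. The graph $\mathsf T$ produces each term of $\delta$ twice, once for each side of the edge, so $c_1=\pm1$. These two signs depend on orientation conventions, and changing them amounts to changing the signs of $\hbar$ and $\lambda$. We normalize $c_0=c_1=1$.

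Since $\pi$ is surjective, the operator in parentheses has square zero. Consider a black vertex that carries a loop and is joined by an edge to a white vertex. This graph arises in the square from $b\mu$ and from $\Delta\delta$, with opposite orientations. Therefore $c_2=c_0c_1=1$.

Finally, reduce modulo $\lambda$ and filter by the number of factors. The associated graded of $\pi$ is the symmetric algebra on the quasi-isomorphism $L_-\to\mathcal C$. So $\pi$ is a quasi-isomorphism modulo $\lambda$, and hence, by completeness, a quasi-isomorphism. ∎

## 4. Rooted graphs and Pfaffian weights

We define the operators in formula (1) and show that $J$ is a chain map. We then prove that a universal chain map of this kind is determined by its leading term. Theorem B follows.

**4.1. Rooted graphs.** A *rooted graph* is a connected graph with a distinguished hair, the *root*, such that:

- the root is the only hair in its face, the *root face*;
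- every other face, called an *input face*, contains at least one hair;
- every black vertex has valence at least three.

Rooted graphs have no automorphisms. The *bare root* is a single white vertex carrying only the root.

An oriented rooted graph $\Gamma$ and a word $x=v_0\cdots v_n\in L$ define an operator $\Gamma(x)$ on $\mathcal N$. Put $v_0$ on the root. Attach $v_1,\dots,v_n$, in order, as new hairs at the corners of the root face; we call these letters the *background*. For each input face remove one factor of the argument and write it on the hairs of that face, respecting cyclic order. Multiply the value by the unused factors, and sum over all choices. In the value, the letters of $x$ precede those of the argument. If $v_0=\epsilon$, it acts as the unit at a black vertex and gives zero at a white vertex.

A rooted graph with $h$ hairs satisfies $2E+h\geq3\nu$, that is, $E\le3(E-\nu)+h$. So only finitely many graphs act on a given element at a given order in $\lambda$. Moreover $E-\nu\ge0$. Equality holds only for the bare root and for graphs with two faces, one cycle and no white vertex.

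If the vertex of the root is black and trivalent, we say that the root *lies on an edge*. The root face then arrives at it along an edge $e'$ and leaves along a different edge $e''$. Otherwise the root *lies in a corner*.

Let $\bar\Gamma$ be obtained by deleting the root, and in the first case joining $e'$ and $e''$ into one edge. Then $\Gamma$ is the same as $\bar\Gamma$ together with a corner or an edge-side of its distinguished face.

Suppose the root of $\Gamma$ lies in a corner, and $s$ is a side of an edge $e$ on the root face. Let $\Gamma_s$ be obtained by moving the root to $s$. If $\Gamma$ is oriented by $O\wedge e$, we orient $\Gamma_s$ by $O\wedge e''\wedge e'$. By (2), the tensor $C_{e''}\otimes C_{e'}\otimes\epsilon$ contracts at the root vertex to $C_e$. So with this orientation, erasing a root that carries $\epsilon$ introduces no sign.

**4.2. Weights.** Give each edge $e$ of $\Gamma$ a length $t_e\ge0$. Let $\ell_1,\dots,\ell_r$ be the lengths of the consecutive sides of the distinguished face of $\bar\Gamma$. We start with the side that contains the root, or that follows its corner. Let $\tau=t_{e'}$ if the root lies on an edge, and $\tau=0$ otherwise. Put
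$$p=\sum_a\ell_a,\qquad\omega_0=\sum_{a<b}d\ell_a\wedge d\ell_b,\qquad\omega_\Gamma=\omega_0+2\,dp\wedge d\tau .$$
On the hyperplane $p=1$ the form $\omega_0$ is Kontsevich's form. Starting the list at the second side changes $\omega_0$ by $2\,dp\wedge d\ell_1$.

Suppose $\Gamma$ has $2m$ edges, all bordering the root face. Let $K_\Gamma$ be the simplex $\{t_e\ge0,\ p\le1\}$, oriented by the order of the edges, and define
$$w(\Gamma)=\int_{K_\Gamma}\omega_\Gamma^{\,m}=\frac{m!}{(2m)!}\cdot\frac{\operatorname{Pf}(\omega_\Gamma)}{2^{e_2(\Gamma)}} .$$
The bare root has weight $1$. For all other graphs put $w(\Gamma)=0$. Formula (1) now reads $J(\gamma)=\sum w(\Gamma)\,\Gamma(\gamma_m)$, and each term is independent of the orientation.

**4.3. The differential of a graph sum.** Consider a sum $\Phi(\gamma)=\sum\phi(\Gamma,m)\,\Gamma(\gamma_m)$, with finitely many $m$ for each $\Gamma$. Its parity $|\Phi|$ is that of the number of edges. Its differential is
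$$(\mathsf d\Phi)(\gamma)=D\,\Phi(\gamma)-(-1)^{|\Phi|}\Phi(d\gamma)-(-1)^{|\Phi|+|\gamma|}\Phi(\gamma)\,D .$$

We need two operations on an edge $e$ of $\Gamma$.

- *Contraction* $\Gamma/e$. If $e$ is not a loop, merge its ends. The new vertex is black exactly when both ends were black. If $e$ is a loop, split its vertex along $e$ into two white vertices.
- *Cutting* $\Gamma\setminus e$, when $e$ does not border the root face. Replace $e$ by two hairs.

Either operation may create a component without the root. If that component has no edges we discard it, and otherwise the result counts as zero. When $\Gamma$ is oriented by $e\wedge O$, the result is oriented by $O$.

**4.4. Lemma.** *The operator $\mathsf d\Phi$ is again a sum over rooted graphs. Its coefficient at $(\Gamma,m)$ is*
$$\sum_e\phi(\Gamma/e,m)-\sum_{e}\phi(\Gamma\setminus e,m)-(-1)^{|\Phi|}\sum_s\phi(\Gamma_s,m+1). \tag{5}$$
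*The second sum is over the edges not bordering the root face. The third is over the sides of the root face, and is present only if the root lies in a corner.*

*Proof.* Leave aside the term $\Phi(uB\gamma)$ for the moment. Every other term is the value of a graph with one additional edge $e$. The terms in which $e$ is not connected to the root cancel between $D\Phi$ and $\Phi D$. The remaining ones are of three kinds.

1. In $D\Phi$, contracting $e$ gives back a graph of $\Phi$. Edges with two black ends are included: by (3), they arise when $m_1$ is commuted past a black vertex.
2. In $\Phi D$, the edge $e$ does not border the root face, and cutting it gives back a graph of $\Phi$.
3. In $\Phi(b\gamma)$, the edge $e$ leads to a black vertex that has no other edge and carries only letters of $\gamma$.

In case 1 the new copy of $C$ is inserted first. In cases 2 and 3 it is inserted later. Moving it to the front cancels the parity factors in the definition of $\mathsf d\Phi$, so these cases appear with a minus sign.

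Remove the background from such a term, and call the remaining graph $\Gamma$. If all its black vertices have valence at least three, then case 3 does not occur. Cases 1 and 2 give the first two sums in (5).

Otherwise $\Gamma$ has a black vertex of valence at most two. It carries background letters, so it touches the root face. There is only one such vertex, since none of the three operations could remove two of them. There are two possibilities.

- The vertex has one edge, and possibly the root. The term occurs once in case 1 and once in case 3, from the same graph of $\Phi$. The two occurrences cancel.
- The vertex has two edges. The term occurs twice in case 1. Contracting either edge gives the same graph, with opposite orientations, so again the two occurrences cancel.

The letter $\epsilon$ needs no separate treatment. We may calculate with it as a strict unit and afterwards set the white words containing it to zero, because these words generate a $D$-invariant ideal.

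It remains to treat $\Phi(uB\gamma)$. Here the root carries $\epsilon$, so only graphs with the root on an edge contribute. Erase the root. The letters of $\gamma$ are then placed around the face in all cyclic ways, and the first letter marks a corner. Regarding that letter as the new root gives the third sum in (5). ∎

**4.5. Proposition.** *We have $\mathsf dJ=0$.*

*Proof.* We must show that (5) vanishes for $\phi=w$ and for each $\Gamma$ with $2m+1$ edges.

Suppose first that some edge does not border the root face. If there are two such edges, every term is zero. If there is exactly one, say $e$, then the only possible terms are $w(\Gamma/e)-w(\Gamma\setminus e)$. These two graphs have the same sequence of sides along the root face and the same position of the root. Their weights are therefore equal.

Now suppose that all edges border the root face, and define $K_\Gamma$ as in (4.2). The facet $t_e=0$ of $K_\Gamma$ is $K_{\Gamma/e}$ with the opposite orientation. On it $\omega_\Gamma$ restricts to $\omega_{\Gamma/e}$. This is clear except for $e=e''$. In that case $\tau=\ell_1$ on the facet, and the claim is the formula in (4.2) for changing the first side. Stokes' theorem gives
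$$\sum_e w(\Gamma/e)=\int_{p=1}\omega_\Gamma^{\,m}=\int_{p=1}\omega_0^{\,m}. \tag{6}$$

If the root lies on an edge, then $\bar\Gamma$ has $2m$ edges. The form $\omega_0^m$ is pulled back from the metrics on $\bar\Gamma$ with $p=1$, a space of dimension $2m-1$. So (6) vanishes, as required.

If the root lies in a corner, then $K_{\Gamma_s}$ consists of the pairs $(t,\tau)$ with $t\in K_\Gamma$ and $0\le\tau\le\ell_s$. Its orientation is that of $K_\Gamma$ followed by $d\tau$. On it
$$\omega_{\Gamma_s}^{\,m+1}=2(m+1)\,dp\wedge\omega_0^m\wedge d\tau,$$
and $dp\wedge\omega_0^m$ does not depend on the choice of first side. Integrating over $\tau$ and summing over $s$, we get
$$\sum_sw(\Gamma_s)=2(m+1)\int_{K_\Gamma}p\,dp\wedge\omega_0^m=2(m+1)\int_0^1p^{2m+1}dp\cdot\int_{p=1}\omega_0^m=\int_{p=1}\omega_0^m .$$
This equals (6), so (5) vanishes. ∎

**4.6. Marked graphs.** To compare $J$ with $J^{\mathcal V}$ we need operators from $\mathcal F$ to $\mathcal N$. A *marking* of a rooted graph assigns to each input face an integer $i\ge0$, together with either one of its hairs or one of the gaps between consecutive hairs.

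Such a face accepts a factor $yu^{-i}$. If a hair is marked, $y$ must be a word $v_0\cdots v_n$, and $v_0$ goes on that hair. If a gap is marked, $y$ must be a word $\epsilon v_1\cdots v_n$, and $v_1\cdots v_n$ is written starting from that gap. Unused factors are mapped by $\pi$.

Let $\mathcal G$ be the space of sums $\sum\phi(\Gamma,m)\Gamma(\gamma_m)$ over marked rooted graphs other than the bare root, with finitely many $m$ for each marked graph. In $\mathcal T$ the coefficients are determined by the operator, as one sees by taking $\gamma$ to be a single letter times $u^m$. Define $\mathsf d$ as in (4.3), with $D^{\mathcal V}$ acting on the source.

**4.7. Lemma.** *The space $\mathcal G$ is closed under $\mathsf d$, and it is acyclic.*

*Proof.* We repeat the calculation of Lemma 4.4. The disconnected terms cancel by Theorem A. The terms $D\Phi$ and $\Phi(d\gamma)$ are treated as before, including the cancellation of black vertices of small valence.

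The connected terms of $\Phi D^{\mathcal V}$ are of two kinds. The operator $uB$, and the part of $b$ that absorbs $\epsilon$, change only the marking. The remaining terms of $b$, and those of $\widehat\beta^{\,\flat}$, feed white vertices of another graph into input faces of $\Gamma$. After the legs carrying $\epsilon$ are erased, that graph has at least one edge. Gluing it to the hairs of $\Gamma$ gives a marked rooted graph with the same root face and more edges. Each marked graph arises in finitely many ways, so $\mathcal G$ is closed under $\mathsf d$.

Filter $\mathcal G$ by the number of edges of $\bar\Gamma$. This filtration is complete. On the associated graded, $\mathsf d$ is a sum of two anticommuting parts. One changes the marking, and the other moves the root. For fixed $\bar\Gamma$ we obtain the $\operatorname{Aut}(\bar\Gamma)$-invariants of the tensor product of a complex of markings and a complex of root positions.

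By (5), the complex of root positions is
$$\cdots\longrightarrow\mathbb K^{\rm corners}\longrightarrow\mathbb K^{\rm sides}\longrightarrow\mathbb K^{\rm corners}\longrightarrow\cdots .$$
Up to sign, the first map takes the difference of the values at the two ends of a side. The second sums over all sides and gives a constant function. Since the bare root is excluded, the distinguished face is a polygon with at least one side. Thus the sequence is exact in characteristic zero.

Choose a contraction of this sequence that is periodic in $m$ and invariant under rotations of the polygon. It anticommutes with the part of $\mathsf d$ that changes the marking, and it preserves the finiteness condition on $m$. So the associated graded is acyclic, and so is $\mathcal G$. ∎

*Proof of Theorem B.* The map $J$ is a chain map by Proposition 4.5. By Theorem A, $J\pi$ is then a cycle. It is a sum over marked rooted graphs, in which the bare root contributes $\pi(\gamma_0)$.

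The operator $\pi J^{\mathcal V}$ is also a cycle. We examine the three terms of (4).

- The first term is the bare root, and contributes $\pi(\gamma_0)$.
- The second is given by the Mukai graph, with one leg as the root. The other leg gives a marked hair or, after it is erased, a marked gap.
- The third is given by the graphs of the string vertices, with one leg as the root and the other legs erased.

In the last two terms the remaining letters of $\gamma$ are distributed over all corners of the root face, so they form a background. Hence $\pi J^{\mathcal V}-J\pi$ is a cycle in $\mathcal G$. By Lemma 4.7,
$$\pi J^{\mathcal V}-J\pi=\mathsf d\eta\qquad\text{for some }\eta\in\mathcal G. \tag{7}$$
This is the required homotopy. The commutation relations follow from those of $J^{\mathcal V}$, because $\pi$ is a quasi-isomorphism. ∎

**4.8. Corollary.** *The string vertices can be chosen so that, for all $g$ and $l$,*
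$$\pi\,\widehat{\mathcal V}_{g,1,l}=\sum_\Gamma w(\Gamma)\,\Gamma\,u^{1-m}.$$
*Here $\pi$ is applied to the outputs. The sum is over rooted graphs of genus $g$ with one face and $l$ white vertices, and $2m$ is the number of edges. For $l=0$ this is a formula for $\widehat{\mathcal V}_{g,1,0}$ itself.*

*Proof.* Evaluate (7) on $1\in\mathcal F$, so that only graphs with one face remain. Grade their terms by $E-2m$. By (5), $\mathsf d$ raises this degree by one. The count in (3.5), with one input and $u$-power $1-m$, shows that $\pi J^{\mathcal V}(\gamma)1$ has degree zero. So we may assume that $E=2m-1$ in every term of $\eta(\gamma)1$.

Choose starting half-edges at the white vertices. This lifts $\eta(\gamma)1$ to an element $\xi$ with one input, of degree zero in the combinatorial DGLA of [CCT].

We have $\pi\xi^\flat=0$ on $\mathcal F$. Indeed, an input $\theta y$ meets only the graphs with $m=1$. These have one edge, while a root carrying $\epsilon$ needs two.

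The gauge transformation by $\xi$ replaces $\mathbb D$ by $e^{\xi^\flat}\mathbb De^{-\xi^\flat}$. It therefore replaces $\pi J^{\mathcal V}(\gamma)1$ by
$$\pi J^{\mathcal V}(\gamma)1-D\,\eta(\gamma)1-\eta(d\gamma)1=J(\gamma)1 .\qquad∎$$

**4.9. The first weights.** Three graphs contribute to $J(\gamma)1$ at order $\lambda$. We list the edges met along the root face, starting from the root, and orient each graph alphabetically.

| graph | edges along the face | $\operatorname{Pf}(\omega_\Gamma)$ | $w(\Gamma)$ |
|---|---|---|---|
| $\mathsf T$ | $a\,a\,b\,b$ | $4$ | $1/2$ |
| $\mathsf E$: genus one figure eight, root in a corner | $a\,b\,a\,b$ | $2$ | $1/4$ |
| $\Theta$: genus one theta graph, root on an edge | $a\,b\,c\,a\,d\,b\,c\,d$ | $8$ | $1/24$ |

These agree with the formulas for $\widehat{\mathcal V}_{0,1,2}$ and $\widehat{\mathcal V}_{1,1,0}$ in [CCT].

## 5. Enumerative invariants from the cubic complex

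In this section $A$ is smooth and has the degeneration property. We recall the definition of CEI, prove Theorem C, and make the functional $\mathbb E_s$ explicit.

**5.1. The total descendent potential.** Let $\bar{\mathcal F}$ be the complex $\mathcal F$ formed with $\bar L$. By [CCT, Section 4] there is a solution $\beta\in\lambda\bar{\mathcal F}$ of the quantum master equation such that $\iota\beta$ is gauge equivalent to $\widehat\beta$. It is unique up to gauge equivalence and constants.

Let $H$ be the shifted Hochschild homology of $A$. A splitting $s$ identifies $HP_*(A)$ with $H((u))$, compatibly with the residue pairings. This gives isotropic subspaces $H_+=uH[[u]]$ and $H_-=H[u^{-1}]$. The Fock module is $(\operatorname{Sym}H_-)[[\lambda]]$, on which $y\in H_-$ acts by multiplication and $x\in H_+$ by $\partial_x$.

The map $y_1\cdots y_n\mapsto J^0(y_1)\cdots J^0(y_n)1$ is an isomorphism of Weyl modules from the Fock module to $H(\bar{\mathcal F},d+\Delta)$. The class of $e^\beta$ corresponds, up to a scalar factor, to the total descendent potential [Cos2, CT]:
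$$\mathcal D^{A,s}=\exp\sum_{g,\,n\ge1}\lambda^{2g-2+n}F_{g,n},\qquad F_{g,n}\in\operatorname{Sym}^nH_- .$$
The CEI are the numbers $\langle x_1,\dots,x_n\rangle^{A,s}_g=\partial_{x_1}\cdots\partial_{x_n}F_{g,n}$. They vanish by convention when $2g-2+n\le0$.

**5.2. Proof of Theorem C.** Work first with $\bar L$, and let $\xi$ be a gauge equivalence from $\widehat\beta$ to $\iota\beta$. By Lemma 3.4, the operator $G=e^\beta e^{\xi^\flat}$ on $(\operatorname{Sym}U)[[\lambda]]$ satisfies
$$G\,\mathbb D=(d+\Delta)\,G .$$
It preserves $\bar{\mathcal F}$, and $G(\Pi\gamma\cdot f)\equiv\Pi\gamma\cdot Gf$ modulo $\bar{\mathcal F}$. Hence $G$ is an isomorphism $(\bar{\mathcal F},D^{\mathcal V})\to(\bar{\mathcal F},d+\Delta)$ that intertwines $J^{\mathcal V}$ with $J^0$ up to homotopy. Every term of $\xi$ has at least one input, so $G(1)=e^\beta$.

Now consider the chain maps
$$(\mathcal N,D)\xleftarrow{\ \pi\ }(\mathcal F,D^{\mathcal V})\xrightarrow{\ q\ }(\bar{\mathcal F},D^{\mathcal V})\xrightarrow{\ G\ }(\bar{\mathcal F},d+\Delta).$$
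The map $\pi$ is a quasi-isomorphism by Theorem A, and it respects the actions on homology by Theorem B. The map $q$ respects the actions by Lemma 3.2. It is a quasi-isomorphism by the filtration argument of (3.5). Both $\pi$ and $q$ send $1$ to $1$.

We obtain an isomorphism of Weyl modules $H(\mathcal N)\cong(\operatorname{Sym}H_-)[[\lambda]]$. After rescaling it sends $1$ to $\mathcal D^{A,s}$. This proves part 1.

A functional on the Fock module that kills all multiples of $H_-$ is a multiple of the constant term. The constant term of $\mathcal D^{A,s}$ is $1$. So $\mathbb E_s$ exists, is unique, and equals the constant term. Therefore $\mathbb E_s(J(x_1)\cdots J(x_n)1)$ is the constant term of $\partial_{x_1}\cdots\partial_{x_n}\mathcal D^{A,s}$. Expanding the exponential gives part 2. ∎

**5.3. A closed formula.** Choose an ordered homogeneous basis of $H_-$, and represent its elements by cycles $y\in L((u))$. The classes $\pi(y_-)$ form a basis of the homology of $(\mathcal C,b)$, which we thereby identify with $H_-$. Choose a contraction $(i,p,h)$ of $\mathcal C$ onto $H_-$, with $1-ip=bh+hb$, and extend it to symmetric algebras. Put
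$$P=p\sum_{j\ge0}\big((b-D)h\big)^j,\qquad\Psi(y_1\cdots y_n)=P\,J(y_1)\cdots J(y_n)\,1,$$
where $y_1\cdots y_n$ is an ordered monomial in the basis.

**5.4. Theorem.** *For a cycle $f\in\mathcal N$, the value $\mathbb E_s(f)$ is the constant term of*
$$\sum_{j\ge0}(1-\Psi)^jPf .$$
*At each order in $\lambda$ all sums are finite.*

*Proof.* The operator $D-b$ either lowers the number of factors or raises the power of $\lambda$. By the homological perturbation lemma, $P$ is a quasi-isomorphism from $\mathcal N$ to $(\operatorname{Sym}H_-)[[\lambda]]$, equipped with a transferred differential.

By (4.1), modulo $\lambda$ the operator $J(y)$ is multiplication by $\pi(y_-)$ plus an operator that removes one factor. So $1-\Psi$ also lowers the degree or raises the power of $\lambda$, and the geometric series inverts $\Psi$. The image of $\Psi$ consists of cycles. Hence the transferred differential vanishes.

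It follows that $\Psi^{-1}Pf$ is the expansion of the class of $f$ in the classes $J(y_1)\cdots J(y_n)1$. The functional $\mathbb E_s$ equals $1$ on the class with $n=0$ and vanishes on all the others. ∎

**5.5. Genus one.** Let $x=\sum_{m\ge1}x_mu^m$ be a cycle representing a class in $H_+$. By (4.9) and Theorem C,
$$\langle x\rangle^{A,s}_1=\frac1{24}\,\Theta(x_2)+\frac14\,\mathsf E(x_1)+\frac12\,\mathbb E_s\big(\mathsf T(x_1)\big).$$
Here the factors of $\lambda$ are omitted, and $\mathbb E_s$ is the functional on chains given by Theorem 5.4, taken modulo $\lambda$. This has the form of the formula in [CT]: a genus one vertex, plus a loop that depends on the splitting. Formula (1) and Theorem 5.4 produce the corresponding expression for every genus and every number of insertions.

## References

[AT] L. Amorim, J. Tu, *On the Morita invariance of categorical enumerative invariants*, arXiv:2209.02744.

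[Bar1] S. Barannikov, *Modular operads and Batalin–Vilkovisky geometry*, Int. Math. Res. Not. (2007).

[Bar2] S. Barannikov, *Noncommutative Batalin–Vilkovisky geometry and matrix integrals*, C. R. Math. Acad. Sci. Paris 348 (2010).

[CCT] A. Căldăraru, K. Costello, J. Tu, *Categorical enumerative invariants, I: String vertices*, arXiv preprint, 2020.

[CT] A. Căldăraru, J. Tu, *Effective categorical enumerative invariants*, arXiv:2404.01499.

[CFL] K. Cieliebak, K. Fukaya, J. Latschev, *Homological algebra related to surfaces with boundary*, Quantum Topol. 11 (2020).

[Cos1] K. Costello, *Topological conformal field theories and Calabi–Yau categories*, Adv. Math. 210 (2007).

[Cos2] K. Costello, *The partition function of a topological field theory*, J. Topol. 2 (2009).

[CL] K. Costello, S. Li, *Quantization of open-closed BCOV theory, I*, arXiv:1505.06703.

[DIZ] P. Di Francesco, C. Itzykson, J.-B. Zuber, *Polynomial averages in the Kontsevich model*, Comm. Math. Phys. 151 (1993).

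[FV] A. H. Fırat, N. Valdes-Meller, *Topological recursion for hyperbolic string field theory*, J. High Energy Phys. (2024).

[GGHZ] G. Ginot, O. Gwilliam, A. Hamilton, M. Zeinalian, *Large N phenomena and quantization of the Loday–Quillen–Tsygan theorem*, arXiv:2108.12109.

[Ham] A. Hamilton, *Noncommutative geometry and compactifications of the moduli space of curves*, J. Noncommut. Geom. 4 (2010).

[Igu] K. Igusa, *Combinatorial Miller–Morita–Mumford classes and Witten cycles*, Algebr. Geom. Topol. 4 (2004).

[Kon] M. Kontsevich, *Intersection theory on the moduli space of curves and the matrix Airy function*, Comm. Math. Phys. 147 (1992).

[KS] M. Kontsevich, Y. Soibelman, *Notes on $A_\infty$-algebras, $A_\infty$-categories and non-commutative geometry*, Lecture Notes in Phys. 757, Springer, 2009.

[Lod] J.-L. Loday, *Cyclic homology*, Springer, 1992.

[Mer] S. Merkulov, *Gravity prop and moduli spaces $\mathcal M_{g,n}$*, arXiv:2108.10644; *Twisting of properads*, arXiv:2209.06742.

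[MW] S. Merkulov, T. Willwacher, *Props of ribbon graphs, involutive Lie bialgebras and moduli spaces of curves*, arXiv:1511.07808.

[Mon] G. Mondello, *Combinatorial classes on $\overline{\mathcal M}_{g,n}$ are tautological*, Int. Math. Res. Not. (2004).

[ST] Y. Shen, J. Tu, *B-model categorical enumerative invariants and holomorphic anomaly equations*, arXiv:2606.07960.

[Tu] J. Tu, *Categorical enumerative invariants of the ground field*, arXiv:2103.01383.

[Ulm1] J. Ulmer, *Kontsevich's cocycle construction and quantization of the Loday–Quillen–Tsygan theorem*, arXiv:2506.15210.

[Ulm2] J. Ulmer, *Open-closed string field theory from Calabi–Yau categories and its applications to enumerative geometry*, arXiv:2603.18186.

[WW] N. Wahl, C. Westerland, *Hochschild homology of structured algebras*, Adv. Math. 288 (2016).
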